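# The Proudman–Stewartson problem: a proof of the nested layer structure between rotating spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the asymptotic description, predicted by Proudman (1956) and Stewartson (1966), of the steady flow between two concentric spheres that rotate rapidly at slightly different rates. As the Ekman number $E$ tends to zero, we obtain the interior flow, the Ekman layers, the shear layers of widths $E^{1/4}$, $E^{2/7}$ and $E^{1/3}$, and the equatorial layer of size $E^{2/5}\times E^{1/5}$, each with its amplitude and profile. We also prove uniqueness for the equatorial layer in its energy space and a three-term expansion of the torque. The global approximation and the equatorial limit extend to the steady Navier–Stokes equations at Rossby numbers up to $cE^{3/4}$.

## 1. Introduction

Fix $\alpha>1$. In the shell $\{1<r<\alpha\}\subset\mathbb R^3$, consider
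$$e_z\times u+\nabla P=E\Delta u,\qquad \operatorname{div}u=0,\qquad u|_{r=1}=0,\qquad u|_{r=\alpha}=e_z\times\mathbf r. \tag{1}$$
Proudman [P] found the formal limit as $E\to0$. It is discontinuous across the cylinder tangent to the inner sphere. Stewartson [S] resolved the discontinuity by matched asymptotics. He found three nested shear layers, and a further layer at the equator, where the Ekman layer degenerates.

Gérard-Varet and Paul [GP] take this picture as the motivating example for their theory of boundary layer expansions. Their theory requires the layer exponents to be constant along the boundary. They end with the open problem of describing solutions near the "turning points" where this fails, such as the equator in (1).

**Previous results.**

- Ekman layers have been justified for flat boundaries [GM], in a cylinder with anisotropic viscosity [BDG], over topography [CFG], and in a ball under a smallness assumption near the equator [Ro].
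- Dalibard and Saint-Raymond [DS] constructed and justified degenerate boundary layers for the scalar Munk equation, the other example in [GP].
- Marcotte, Dormy and Soward [MDS] refined Stewartson's formal analysis and computed the equatorial layer numerically.
- Rax [Ra] studied the equatorial layer equations as a separate model. He proved existence in the energy space, and uniqueness under an additional $L^2$ assumption. He left uniqueness in the energy space open.

To our knowledge, neither Proudman's limit nor any of Stewartson's layers had been derived rigorously from (1). We derive all of them, and we settle Rax's question. The scalings and the formal profiles are those of [P, S]. The convergence theorems, the error bounds and the uniqueness theorem are new.

**Method.** The layers carry the following amounts of dissipation.

| Ekman | $E^{1/4}$ | $E^{2/7}$ | equatorial | $E^{1/3}$ |
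|---|---|---|---|---|
| $E^{1/2}$ | $E^{3/4}$ | $E^{11/14}$ | $E^{61/70}$ | $E^{19/21}$ |

We build an explicit approximation whose error has exactly the dissipation of the equatorial layer. This captures the first three layers and gives compactness at the equator, where a Liouville theorem identifies the limit. The $E^{1/3}$ layer is smaller than the error, and we recover it by duality.

## 2. Results

We write $\langle t\rangle=(1+t^2)^{1/2}$. Implicit constants never depend on $E$, which is assumed small.

### The scalar system

The solution of (1) is unique, hence axisymmetric. In cylindrical coordinates $(s,\varphi,z)$, write
$$u=s\omega\,e_\varphi+\operatorname{curl}(s\psi\,e_\varphi),\qquad U=(\omega,\psi).$$
Then $\omega$ is even in $z$ and $\psi$ is odd. We call such pairs *symmetric*.

Following a classical device, we regard functions of $(s,z)$ as $O(4)$-invariant functions on the shell $\Omega=\{1<r<\alpha\}\subset\mathbb R^4\times\mathbb R$. Put $x=(s^2-1)/2$. On scalars, from now on,
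$$\Delta=\partial_s^2+\tfrac3s\partial_s+\partial_z^2=(1+2x)\partial_x^2+4\partial_x+\partial_z^2.$$
Integrals over $\Omega$ use the measure $s^3\,ds\,dz=s^2\,dx\,dz$, and we use $(x,z)$ as arguments. Problem (1) becomes
$$E\Delta\omega+\partial_z\psi=0,\qquad E\Delta^2\psi-\partial_z\omega=0, \tag{2}$$
with $\omega=0$ at $r=1$, $\omega=1$ at $r=\alpha$, and $\psi\in H^2_0(\Omega)$.

Let $\mathcal V$ be the space of invariant pairs $W=(w,\sigma)\in H_0^1\times H_0^2$, and set
$$\|W\|^2=E\int|\nabla w|^2+|\Delta\sigma|^2,$$
$$B(U,W)=\int E\nabla\omega\cdot\nabla w+E\Delta\psi\,\Delta\sigma+\psi\,\partial_zw+\omega\,\partial_z\sigma .$$
For $W\in\mathcal V$ we have $B(U,W)=0$ and $B(W,W)=\|W\|^2$. Elements of $\mathcal V$ correspond to axisymmetric solenoidal fields $u_W\in H^1_0$ in three dimensions. We have $E\|\nabla u_W\|_{L^2}^2=2\pi\|W\|^2$, and $2\pi B$ is the bilinear form of (1).

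### The profiles

Let $H=\sqrt{\alpha^2-1}$. The upper half of the shell is $z_-(x)<z<z_+(x)$, where
$$z_+=\sqrt{H^2-2x},\qquad z_-=\sqrt{2|x|}\,1_{x<0},\qquad h=z_+-z_-.$$
The Ekman pumping coefficients and Proudman's angular velocity are
$$p_+=\Big(\frac{E\alpha}{2z_+}\Big)^{1/2},\qquad p_-=2^{-3/4}E^{1/2}|x|^{-1/4}1_{x<0},\qquad G_0=\frac{p_+}{p_++p_-}.$$
Let $x_*=H^2/4$. Let $G(x)$ be the $C^1$ solution, regular on the axis, of the quasi-geostrophic equation
$$-Eh\,\Delta G+p_-G+p_+(G-1)=0\quad(x<x_*),\qquad G(x_*)=1. \tag{3}$$
Extend $G$ by $1$, and put $g=G(0)$. Define
$$\lambda_4=(2H^3E/\alpha)^{1/4},\qquad \lambda_7=(8H^4E^2)^{1/7},\qquad \beta=\Big(\frac47\Big)^{1/7}\frac{\Gamma(3/7)}{\Gamma(4/7)},$$
$$\mathcal F(t)=\frac{2(4/7)^{4/7}}{\Gamma(4/7)}\,|t|^{1/2}K_{4/7}\big(\tfrac87|t|^{7/8}\big)\quad(t<0),\qquad \mathcal F(t)=1+\beta t\quad(t\ge0),$$
$$\Theta(\xi,z)=\frac{2^{-3/4}\Gamma(3/4)}{\pi}\int_0^\infty k^{-3/4}\cos\Big(k\xi+\frac{3\pi}8\Big)\frac{\sinh k^3(H-z)}{\sinh k^3H}\,dk .$$
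Here $K_{4/7}$ is the modified Bessel function. The function $\Theta$ is the Fourier solution of $(\partial_\xi^6+\partial_z^2)\Theta=0$ with $\Theta(\xi,0)=2^{-3/4}|\xi|^{-1/4}1_{\xi<0}$ and $\Theta(\xi,H)=0$.

The Ekman profiles are
$$a(\zeta)=e^{-\zeta}\cos\zeta,\qquad b(\zeta)=e^{-\zeta}(\cos\zeta+\sin\zeta).$$
They satisfy $a'=-b$, $b'''=4a$, $a(0)=b(0)=1$ and $b'(0)=0$.

Fix a smooth even cutoff $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and let $\theta=1-\chi$. Fix a smooth even function $M\ge1/2$, nondecreasing on $\mathbb R_+$, with $M(Z)=|Z|$ for $|Z|\ge1$.

The equatorial system is
$$V_{XX}+\Psi_Z=0,\qquad \Psi_{XXXX}-V_Z=0\qquad\text{in }\mathcal P=\{Y:=X+Z^2/2>0\}. \tag{4}$$
Its energy space $\mathcal H$ consists of the symmetric pairs whose extensions by zero lie in $L^2_{\rm loc}(\mathbb R^2)$ and satisfy $V_X,\Psi_{XX}\in L^2(\mathbb R^2)$. This includes the no-slip condition on the parabola. The Ekman layer of unit amplitude is represented, with $\zeta=Y\sqrt{M(Z)/2}$, by
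$$V_0=1-a(\zeta),\qquad \Psi_0=-\tfrac43\,2^{-3/4}\operatorname{sgn}(Z)\,(1-b(\zeta))\,\partial_X\big[\theta(X/M^{1/3})\,|X|^{3/4}1_{X<0}\big].$$
This pair has infinite energy.

### Statements

**Theorem 1.** As $E\to0$, we have $g\sim\lambda_7/(\beta\lambda_4)\asymp E^{1/28}$, and the solution of (1) has the following properties.

**(a) Global approximation.** Let $U_a$ be the explicit pair (8), formed from $G$ and two Ekman layers. Then $\|U-U_a\|^2\asymp E^{61/70}$.

**(b) Interior flow, and the $E^{1/4}$ and $E^{2/7}$ layers.** For every compact $K\subset\Omega\cap\{s>0\}$,
$$\sup_K|\omega-G|\le C_KE^{17/280}=o(g).$$
In particular $\omega\to G_0$ locally uniformly in $\Omega\cap\{s\ne0,1\}$. Locally uniformly for $(t,z)\in\mathbb R\times(0,H)$,
$$\omega(\lambda_4t,z)\to\max(0,1-e^{-t}),\qquad g^{-1}\omega(\lambda_7t,z)\to\mathcal F(t).$$
Moreover $E^{-1/2}\big(\psi-p_+(1-G_0)\big)\to0$ in distributions on $\Omega\cap\{z>0\}$.

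**(c) The $E^{1/3}$ layer.** In $C^\infty_{\rm loc}(\mathbb R\times(0,H))$,
$$g^{-1}E^{-5/12}\,\psi(E^{1/3}\xi,z)\to\Theta(\xi,z).$$

**(d) The equatorial layer.** System (4) has exactly one solution $(V,\Psi)\in(V_0,\Psi_0)+\mathcal H$. It does not depend on $\alpha$. In $C^\infty_{\rm loc}(\mathcal P)$,
$$g^{-1}\big(\omega,\;E^{-2/5}\psi\big)(E^{2/5}X,E^{1/5}Z)\to(V,\Psi).$$

**(e) Torque.** The torque $T=E\int_{r=\alpha}s^2\partial_r\omega\,dS$, computed on the sphere in $\mathbb R^3$, satisfies
$$\frac T{4\pi}=\int_0^\alpha p_+(1-G)\,s^3ds+O(E^{61/70})=\int_0^1\frac{p_+p_-}{p_++p_-}\,s^3ds+\frac{EH}{\lambda_4}(1-g)+O(E^{23/28}).$$
This gives three explicit terms, of orders $E^{1/2}$, $E^{3/4}$ and $E^{11/14}$.

**Theorem 2.** The only solution of (4) in $\mathcal H$ is zero.

After rescaling and reflection across $Z=0$, this is the uniqueness statement left open in [Ra, case (I)].

**Theorem 3.** There is $c=c(\alpha)>0$ with the following property. Add $\mathrm{Ro}\,(u\cdot\nabla)u$ to the left side of the momentum equation in (1), with $|\mathrm{Ro}|\le cE^{3/4}$. The resulting Navier–Stokes problem has exactly one $H^1$ solution. It is axisymmetric, it satisfies (a), and it satisfies (d) with convergence in distributions.

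The Reynolds number $|\mathrm{Ro}|/E$ in Theorem 3 may be as large as $cE^{-1/4}$.

Throughout the proofs,
$$\varepsilon=E^{1/5},\qquad \kappa=E^{1/28},\qquad \mathcal E=\kappa^2E^{4/5}=E^{61/70},\qquad \mu(d)=\kappa+E^{-1/8}d^{1/2}.$$
Note that $E^{7/8}|\log E|\ll\mathcal E$, and that $\mu(d)\lesssim\kappa$ for $d\lesssim E^{1/3}$.

## 3. The quasi-geostrophic equation

After division by $h$, equation (3) is a coercive radial problem in a ball of $\mathbb R^4$. It has a unique solution, which is $C^1$ and is smooth for $x\ne0$. The maximum principle gives $0\le G\le1$.

**Lemma 4.** We have $g\sim\lambda_7/(\beta\lambda_4)$. For $x<0$ and $t=x/\lambda_7$,
$$|G-G_0|\lesssim\kappa\langle t\rangle^{-3/2},\qquad |\Delta G|\lesssim\kappa\lambda_7^{-2}|t|^{-1/4}\langle t\rangle^{-3/2},\qquad |G'|\lesssim\kappa\lambda_7^{-1}\langle t\rangle^{-3/4}. \tag{5}$$
For $0<x<x_*$ and $j\le2$,
$$|\partial_x^j(1-G)|\lesssim\lambda_4^{-j}e^{-cx/\lambda_4},\qquad G'(0)=(1-g)/\lambda_4+O(1). \tag{6}$$
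Finally, $G(\lambda_4t)\to\max(0,1-e^{-t})$ and $G(\lambda_7t)/g\to\mathcal F(t)$ locally uniformly.

*Proof.* For $x>0$, the function $y=1-G$ satisfies $\Delta y=(p_+/Eh)\,y$. The coefficient is $\lambda_4^{-2}(1+O(x))$ and is at least $\lambda_4^{-2}$. The barrier $e^{-cx/\lambda_4}$, followed by interpolation on intervals of length $\lambda_4$, gives the first part of (6). Hence $y''-\lambda_4^{-2}y=O(\lambda_4^{-1})$. Multiplying by $e^{-x/\lambda_4}$ and integrating gives the second part.

For $x<0$, let $\mathcal L=-Eh\Delta+p_-+p_+$ and $d=|x|+C_0\lambda_7$. Since $\lambda_7^{7/4}\asymp E^{1/2}$, for a large fixed $C_0$ we have
$$\mathcal Ld^{-3/2}\ge(cE^{1/2}d^{-1/4}-CEd^{-2})\,d^{-3/2}\gtrsim E^{1/2}d^{-7/4}.$$
Put $\tilde G=\theta(t)G_0$. Since $|\nabla^jG_0|\lesssim|x|^{1/4-j}$,
$$\mathcal L(G-\tilde G)=\chi(t)p_++Eh\Delta\tilde G=O(Ed^{-7/4}).$$
The maximum principle and $\lambda_7^{1/4}\asymp\kappa^2$ give the first bound in (5), with $g+\kappa^2$ in place of $\kappa$. The other two follow, with the same replacement, from
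$$Eh\Delta G=(p_++p_-)(G-G_0),\qquad G'=s^{-4}\int_0^s(\Delta G)\,s^3ds.$$

Comparing the bound on $G'(0)$ with (6) gives $g\gtrsim\kappa$. The functions $G(\lambda_7t)/g$ are therefore precompact in $C^1_{\rm loc}((-\infty,0])$. Every limit decays at $-\infty$, equals $1$ at $0$, and solves $f''=|t|^{-1/4}f$. It is therefore $\mathcal F$, and the expansion of $K_{4/7}$ at zero gives $\mathcal F'(0^-)=\beta$. Thus
$$g(\beta+o(1))/\lambda_7=(1-g)/\lambda_4+O(1).$$
This proves the asymptotics of $g$, and hence (5). The remaining limits follow from (5), (6) and the equation for $y$. ∎

We now cut off $1-G$ smoothly between $x_*/4$ and $x_*/2$. This changes $G$, and equation (3), by $O(E^\infty)$. We omit such errors from now on. Since $\kappa/\lambda_7\asymp E^{-1/4}$, Lemma 4 gives, for all $x$ and $j\le2$,
$$|\nabla G|\lesssim \frac{E^{-1/8}}{(|x|+E^{1/4})^{1/2}},\qquad |\nabla^2G|\lesssim E^{-1/2}|x|^{-1/4},\qquad |x|^j|\nabla^jG|\lesssim\mu(|x|). \tag{7}$$

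## 4. The global estimate

### 4.1 The approximation

For $z>0$ set
$$\Phi_-=p_-G,\quad \Phi_+=p_+(1-G),\quad A=\frac{z_+\Phi_--z_-\Phi_+}{h},\quad \Phi^0=\Big(1-\frac z{z_+}\Big)A+\frac z{z_+}\Phi_+ .$$
Then $\Phi^0=\Phi_\pm$ at $z=z_\pm$, and (3) says that $\partial_z\Phi^0=-E\Delta G$.

The function $A$ vanishes for $x>0$ and is singular at $x=0^-$. We cut off its *primitive*, at a scale that depends on the height. This makes the resulting error an $x$-derivative. Let
$$m(z)=\varepsilon M(z/\varepsilon),\qquad \ell(z)=(Em)^{1/3},\qquad Q=\chi(x/\ell)\int_0^xA\,dx',$$
$$\tilde A=A-\partial_xQ,\qquad \Phi=\Big(1-\frac z{z_+}\Big)\tilde A+\frac z{z_+}\Phi_+ .$$
The function $\tilde A$ is supported in $x\le-\ell$, which forces $z\gtrsim\varepsilon$ in $\Omega$. So the odd extension of $\Phi$ belongs to $H^2(\Omega)$.

With $R_-=1$ and $R_+=\alpha$, put
$$\rho_\pm=\frac{|r^2-R_\pm^2|}{2R_\pm},\qquad \delta_\pm=\Big(\frac{2ER_\pm}{m}\Big)^{1/2},\qquad \zeta_\pm=\frac{\rho_\pm}{\delta_\pm}.$$
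For a small fixed $c_0$, let $a_\pm=\chi(\rho_\pm/c_0)a(\zeta_\pm)$ and $b_\pm=\chi(\rho_\pm/c_0)b(\zeta_\pm)$. These cutoffs cause only $O(E^\infty)$ errors. Define
$$U_a=(\omega_a,\psi_a)=\Big(G-Ga_--(G-1)a_+,\ \ \Phi\,(1-b_--b_+)\Big). \tag{8}$$
The boundary conditions hold exactly, so $U_e=(\omega_e,\psi_e):=U-U_a\in\mathcal V$.

For $j=0,1,2$ respectively, (7) gives $|\nabla^j\Phi_+|\lesssim E^{1/2}$, $E^{1/4}$ and $|x|^{-1/4}$. Using also $|x|^{1/4}\lesssim\mu(|x|)$, $|\partial_z^j\ell|\lesssim\ell m^{-j}$ and $\ell\lesssim m$, we get, for $x<0$ and $j\le2$,
$$|x|^j\big(|\nabla^jA|+|\nabla^j\tilde A|+|\nabla^j\Phi^0|\big)+m|\partial_z\tilde A|\lesssim p_-\,\mu(|x|). \tag{9}$$
Since $\mu(|x|)\lesssim\kappa\langle x/\ell\rangle^{1/2}$, it follows that
$$|Q|+m|\partial_zQ|\lesssim\kappa E^{1/2}\ell^{3/4}1_{|x|\le2\ell},\qquad \int|\nabla^j\tilde A|^2dx\lesssim\kappa^2E\,\ell^{1/2-2j}\quad(j=1,2). \tag{10}$$

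### 4.2 The Ekman layers, up to the equator

Let $\Omega_\pm=\{\rho_\pm<2c_0,\ x<x_*,\ z>0\}$. On $\Omega_+$ we have $m=z\asymp1$. Set
$$(\gamma,\iota)=(G,1)\ \text{ on }\Omega_-,\qquad (\gamma,\iota)=(G-1,-1)\ \text{ on }\Omega_+,$$
and drop the subscripts on $\rho,\delta,\zeta,p$. The local small parameter is
$$\eta=\delta/m^2\asymp(\varepsilon/m)^{5/2}\lesssim1.$$
We have $|\partial_z^j\delta|\lesssim\delta m^{-j}$ and $z/m=1+O(\eta)$. Differentiating $\zeta=\rho/\delta$ gives
$$\delta^2|\nabla\zeta|^2=1+O(\eta\langle\zeta\rangle^2),\qquad \delta^2\Delta\zeta=O(\eta\langle\zeta\rangle),\qquad \partial_z\zeta=\frac{2\iota E}{\delta^3}\big(1+O(\eta\langle\zeta\rangle)\big). \tag{11}$$
All errors in the layers will be controlled by
$$N=|\gamma|\Big(\eta+\Big|\frac p\delta-\frac12\Big|\Big)+\delta|\nabla\gamma|+\delta^2|\Delta\gamma|+\Big|\frac\Phi\delta-\frac{\iota\gamma}2\Big|+|\nabla\Phi|+\frac{|\partial_z\Phi|}m+\delta|\Delta\Phi| .$$

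**Lemma 5.** For a fixed constant $C$:

- On $\Omega_-$, $N\lesssim\varpi\,\eta\,\mu(m^2)$, where $\varpi=\langle\zeta\rangle^C(1+|\delta/x|^{1/4})$.
- On $\Omega_+$, $N\lesssim\langle\zeta\rangle^Cn(x)$, where $n=E^{3/8}(|x|+E^{1/4})^{-1/2}+E^{1/2}|x|^{-1/4}$.

In both regions $|\Phi|\lesssim\langle\zeta\rangle^C\delta$, and
$$E\int_{\Omega_\pm}\delta^{-2}\big(|\gamma|N+N^2\big)e^{-\zeta/2}\lesssim\mathcal E. \tag{12}$$

*Proof.* On $\Omega_-$ we have $x=\delta\zeta-z^2/2$. Write $\mu=\mu(m^2)$, and note that $\eta\mu\lesssim\kappa$. Let $c_1$ be a small constant.

*Case $\eta\langle\zeta\rangle\le c_1$.* Here $m=z$ and $z_-^2=z^2(1-2\eta\zeta)$. Hence $-x\asymp m^2$ and $p_-/\delta=\frac12+O(\eta\zeta)$. Also $|x|>2\ell$, so $\Phi=\Phi^0$. By (7) and (9),
$$\delta^j|\nabla^jG|+\delta^{j-1}|\nabla^j\Phi|\lesssim\eta^j\mu\qquad(j\le2).$$
Moreover $|\partial_z\Phi|/m=E|\Delta G|/m\lesssim\eta^2\mu$. Finally $z-z_-\lesssim\delta\zeta/m$, so
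$$|\Phi-p_-G|/\delta=(z-z_-)E|\Delta G|/\delta\lesssim\zeta\eta^2\mu.$$
These bounds cover every term of $N$.

*Case $\eta\langle\zeta\rangle>c_1$.* In this paragraph, constants may contain powers of $\langle\zeta\rangle$. Then $m\asymp\varepsilon$, $\delta\asymp\varepsilon^2$, $\eta\asymp1$, $|x|\lesssim\varepsilon^2$ and $\mu\asymp\kappa$. On the support of $\tilde A$ we have $|x|\asymp p_-\asymp\varepsilon^2$. So by (9), $\tilde A$ contributes $O(\kappa)$ to $N$. By (7), the contributions of $G$ and $\Phi_+$ are bounded by
$$\kappa+\varepsilon^2E^{-1/4}+E^{1/2}\varepsilon^{-2}+(\kappa+\varepsilon)|\delta/x|^{1/4}\lesssim\kappa\,(1+|\delta/x|^{1/4}).$$
The singular factor comes only from $p_-G$ and from second derivatives. This proves the pointwise bounds on $\Omega_-$.

At fixed $z$ we have $dx=\delta\,d\zeta$, and $x/\delta$ is a translate of $\zeta$. Hence $\int\varpi^2e^{-\zeta/2}d\zeta\lesssim1$. Also $G+N\lesssim\varpi\min(1,\mu)$. The integral (12) over $\Omega_-$ is therefore bounded by a multiple of
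$$E\int_0^\alpha\frac{\mu\min(1,\mu)}{m^2}\,dz\lesssim E\int_0^\alpha\Big(\frac{\kappa^2}{m^2}+\frac{E^{-1/8}}m\Big)dz\lesssim\mathcal E .$$

On $\Omega_+$ we have $\delta\asymp\eta\asymp E^{1/2}$ and $p_+/\delta=\frac12+O(\delta\zeta)$. Write
$$\Phi=\Phi_++(\tilde A-\Phi_+)(1-z/z_+),\qquad 1-z/z_+=O(\delta\zeta).$$
On the support of $\tilde A$ we have $|x|\gtrsim E^{1/3}$, so (9) gives $\delta^j|\nabla^j\tilde A|\lesssim E^{3/8}$. Together with (7), this gives the pointwise bounds. Integrating first in $z$ bounds (12) by $CE^{1/2}\int(n+n^2)\,dx\lesssim E^{7/8}$. ∎

### 4.3 The residual

We will use Hardy's inequality in the form
$$\|w/\rho_\pm\|_{L^2}+\|\sigma/\rho_\pm^2\|_{L^2}\lesssim E^{-1/2}\|W\|\qquad(W\in\mathcal V).$$

**Proposition 6.** For all $W\in\mathcal V$,
$$|B(U_e,W)|=|B(U_a,W)|\lesssim\mathcal E^{1/2}\|W\|. \tag{13}$$
In particular $\|U_e\|^2\lesssim\mathcal E$. Also $E\int|\Delta\Phi|^2\lesssim\mathcal E$.

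*Proof.* We write the estimates for $z>0$. The lower half is identical.

*Interior part.* Since $G$ does not depend on $z$,
$$B((G,\Phi),W)=\int(-E\Delta G-\partial_z\Phi)\,w+E\int\Delta\Phi\,\Delta\sigma,$$
where
$$-E\Delta G-\partial_z\Phi=\partial_z(\Phi^0-\Phi)=(1-z/z_+)\,\partial_x\partial_zQ-z_+^{-1}\partial_xQ.$$
Integrate by parts in $x$ and use Poincaré's inequality. The square of the dual norm is at most a multiple of
$$E^{-1}\int(Q^2+|\partial_zQ|^2)+E\int|\Delta\Phi|^2 .$$
By (10) and the bounds on $\Phi_+$, this is at most a multiple of
$$E+\kappa^2\int_0^\alpha\big(\ell^{5/2}m^{-2}+E^2\ell^{-7/2}\big)dz\lesssim E+\kappa^2E^{5/6}\int_0^\alpha m^{-7/6}dz\lesssim\mathcal E .$$

*Layer parts.* Let $U_L=(\omega_L,\psi_L)=(-\gamma a(\zeta),-\Phi b(\zeta))$, and let
$$J=-\iota\,\frac zm\,\frac{\gamma\,b''(\zeta)}{2\delta}.$$
The factor $z/m$ makes $J$ odd and $H^2$ across $z=0$. Write $O^*(f)$ for $O(e^{-\zeta/2}f)$. The product rule, (11), and the identities $a'=-b$, $b'''=4a$ give
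$$\begin{aligned}
E\Delta\omega_L&=E\delta^{-2}\big(\gamma b'+O^*(N)\big),&\qquad \partial_z\psi_L&=E\delta^{-2}\big(-\gamma b'+O^*(N)\big),\\
E\Delta J&=E\delta^{-3}\big(2\iota\gamma b+O^*(N)\big),&\partial_z\omega_L&=E\delta^{-3}\big(2\iota\gamma b+O^*(N)\big),\\
\Delta\psi_L&=J+O^*(N/\delta),&\nabla\omega_L&=\gamma b\nabla\zeta+O^*(N/\delta).
\end{aligned}\tag{14}$$
Now
$$B(U_L,W)=-\int(E\Delta\omega_L+\partial_z\psi_L)\,w+E\int(\Delta\psi_L-J)\Delta\sigma+\int(E\Delta J-\partial_z\omega_L)\,\sigma .$$
The leading terms cancel, which leaves
$$|B(U_L,W)|\lesssim E\int\delta^{-1}Ne^{-\zeta/4}\Big(\frac{|w|}\rho+|\Delta\sigma|+\frac{|\sigma|}{\rho^2}\Big).$$
Hardy's inequality and (12) give (13). Taking $W=U_e$ gives $\|U_e\|^2\lesssim\mathcal E$. ∎

This is the upper bound in (a). The lower bound is proved in Section 7.

## 5. The interior flow: proof of (b)

By (2), the functions $\omega$, $\psi$ and $\Delta\psi$ all solve $(E^2\Delta^3+\partial_z^2)f=0$.

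**Lemma 7.** Let $(\lambda,\nu)$ be $(E^{1/3},1)$ or $(\varepsilon^2,\varepsilon)$, and let $x_0$ range over a compact subset of $(-\frac12,\infty)$. Let $O'\Subset O\subset\mathbb R^2$ be bounded open sets. Suppose that $f$ solves the equation above at the points $(x_0+\lambda\xi,\nu\tau)$ with $(\xi,\tau)\in O$. Then $\hat f(\xi,\tau)=f(x_0+\lambda\xi,\nu\tau)$ satisfies
$$\|\hat f\|_{C^j(O')}\le C_{j,k}\|\hat f\|_{H^{-k}(O)}\qquad\text{for all }j,k\ge0,$$
uniformly in $E$.

*Proof.* This is the usual parametrix argument [Hö, §11.1], with uniform constants. Write the variable of $\mathbb R^4$ as $y_0+\lambda y$, where $|y_0|^2=1+2x_0$. Then $\xi=y_0\cdot y+\lambda|y|^2/2$ is a uniformly smooth coordinate on bounded sets of $y$.

In the variables $(y,\tau)$ the equation has constant coefficients. Its symbol, up to a constant factor, is
$$L(k,n)=\big(|k|^2+(\lambda/\nu)^2n^2\big)^3+n^2 .$$
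For $|(k,n)|\ge1$ we have, uniformly, $L\gtrsim|(k,n)|^2$ and $|\nabla^iL|\lesssim L^{1-i/6}$. Hence $|\nabla^i(1/L)|\lesssim|(k,n)|^{-2-i/3}$.

The kernel of the multiplier $\theta(|(k,n)|)/L$ is therefore smooth away from the origin, with uniform bounds. It inverts the operator up to a fixed smoothing operator. Apply it to the equation for the product of $f$ with a cutoff. ∎

By the uniform boundedness principle, a sequence of such rescaled solutions that converges in distributions also converges in $C^\infty_{\rm loc}$.

Fix a smooth $j\ge0$, supported in $[-1,0]$, with integral one, and put $j_d(t)=d^{-1}j(t/d)$. Let $(x_0,z_0)\in K$ with $z_0\ge0$, and let $\tau>0$ be small, depending only on $K$. Set
$$\bar\omega(x)=\int\omega_e(x,z)\,j_\tau(z-z_0)\,dz,\qquad \sigma=\theta(\zeta_+)\,s^{-2}j_{\lambda_4}(x-x_0)\int_{-\infty}^zj_\tau(z'-z_0)\,dz'.$$
Then $(0,\sigma)\in\mathcal V$, and
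$$\|(0,\sigma)\|^2\lesssim E\lambda_4^{-2}\big(\lambda_4E^{-3/2}+\lambda_4^{-3}\big)\lesssim E^{-3/4}.$$
Proposition 6 gives $\int\omega_e\partial_z\sigma=O(E^{-3/8}\mathcal E^{1/2})$. The term in which $\partial_z$ falls on $\theta(\zeta_+)$ is bounded by a multiple of
$$\|\omega_e/\rho_+\|_{L^2}\,\lambda_4^{-1}(\lambda_4E^{1/2})^{1/2}\lesssim E^{-3/8}\mathcal E^{1/2}.$$
So the average $\int\bar\omega\,j_{\lambda_4}(x-x_0)\,dx$ is $O(E^{-3/8}\mathcal E^{1/2})$. The oscillation of $\bar\omega$ on $|x-x_0|\le\lambda_4$ is $O(\lambda_4^{1/2}\|\nabla\omega_e\|_{L^2})$, which has the same bound. Thus
$$|\bar\omega(x_0)|\lesssim E^{-3/8}\mathcal E^{1/2}=E^{17/280}.$$

Near $K$ we have $U_a=(G,\Phi)$, so the $L^2$ norm of $\Delta\psi$ there is $O(E^{-1/2}\mathcal E^{1/2})$. Lemma 7, applied to $\Delta\psi$, gives
$$|\partial_z\omega|=E|\Delta^2\psi|\lesssim E\cdot E^{-2/3}\cdot E^{-1/6}\cdot E^{-1/2}\mathcal E^{1/2}=E^{-1/3}\mathcal E^{1/2}$$
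near $K$. Hence $|\omega-G|\lesssim E^{17/280}$ at $(x_0,z_0)$. The limits of $\omega$ now follow from Lemma 4.

Finally, let $f\in C_c^\infty(\Omega\cap\{z>0\})$ and put $w=\theta(\zeta_+)\int_{-\infty}^zf\,dz'$. Then $\|(w,0)\|\lesssim E^{1/4}$. As above, (13) and Hardy's inequality give
$$\int\psi_ef=O(E^{1/4}\mathcal E^{1/2})=o(E^{1/2}).$$
We also have $|\Phi^0|\lesssim E^{1/2}|x|^{-1/4}$, $\int|\partial_xQ|=o(E^{1/2})$, and $p_-G_0=p_+(1-G_0)$. Dominated convergence gives $E^{-1/2}(\Phi-p_+(1-G_0))\to0$ in $L^1_{\rm loc}$. This proves (b). ∎

## 6. The $E^{1/3}$ layer: proof of (c)

Let $\lambda=E^{1/3}$ and $\xi=x/\lambda$. Let $\mathcal S$ be the space of smooth functions of $(\xi,z)$ that are Schwartz in $\xi$, and odd and $2H$-periodic in $z$. The operator $\partial_z^2+\partial_\xi^6$ is invertible on $\mathcal S$, because its symbol is $-(n\pi/H)^2-k^6$ with $n\ge1$.

**The adjoint solution.** Fix $f\in C_c^\infty(\mathbb R\times(0,H))$ and extend it to an element of $\mathcal S$. Let $q_0=(\partial_z^2+\partial_\xi^6)^{-1}f$. Since
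$$\lambda^2\Delta=\partial_\xi^2+\lambda(2\xi\partial_\xi^2+4\partial_\xi)+\lambda^2\partial_z^2,$$
we can successively choose $q_1,\dots,q_5\in\mathcal S$ so that $q=\sum\lambda^iq_i$ satisfies $(\partial_z^2+E^2\Delta^3)q=f+O(E^2)$. Put $w=\partial_zq$ and $\sigma=E\Delta q$. Then
$$\partial_z\sigma-E\Delta w=0,\qquad \partial_zw+E\Delta^2\sigma=f+O(E^2).$$

Let $\vartheta=\theta(\zeta_-)\theta(\zeta_+)$. Integrate by parts in $B(U,(\vartheta w,\vartheta\sigma))=0$, and restrict to $z>0$ by symmetry. Since $\|\psi\|_{L^2}\lesssim E^{-1/2}$, we obtain
$$-\int\psi f=\int w\,\big(E\nabla\omega\cdot\nabla\vartheta+\psi\,\partial_z\vartheta\big)+\mathcal R+O(E), \tag{15}$$
where
$$\mathcal R=\int-E\omega\nabla\vartheta\cdot\nabla w+\omega\sigma\,\partial_z\vartheta+E\Delta\psi\,[\Delta,\vartheta]\sigma+E\psi\,[\Delta,\vartheta]\Delta\sigma .$$
We evaluate the right side of (15) up to $o(\kappa E^{3/4})$.

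**Error terms.** Up to $O(E^\infty)$, the integrands are supported in $\Sigma_\pm=\Omega_\pm\cap\{1\le\zeta_\pm\le2\}$. There $|\nabla^j\vartheta|\lesssim\delta^{-j}$ and $|\partial_z\vartheta|\lesssim E\delta^{-3}$. Put
$$D(U)=\frac{|\omega|}\delta+|\nabla\omega|+\frac{|\psi|}{\delta^2}+|\Delta\psi|,\qquad I_\pm(U)=E\int_{\Sigma_\pm}\delta^{-1}\langle\xi\rangle^{-4}D(U).$$
The contribution of $\Sigma_\pm$ to the first integral on the right of (15) is $O(I_\pm(U))$.

Let $d=\lambda+\operatorname{dist}(z,H\mathbb Z)$. Elements of $\mathcal S$ vanish for $z\in H\mathbb Z$, so
$$|\nabla^j\sigma|\lesssim\lambda^{1-j}d\,\langle\xi\rangle^{-5},\qquad |\nabla w|\lesssim\lambda^{-1}\langle\xi\rangle^{-5}.$$
We have $\delta/\lambda\lesssim E^{1/15}$. The integrand of $\mathcal R$ is therefore bounded by a multiple of
$$E\delta^{-1}D(U)\,\big(\delta/\lambda+\lambda d/\delta\big)\langle\xi\rangle^{-5}.$$
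On $\Sigma_-$ we have $\langle\xi\rangle\asymp1+m^2/\lambda$ and $d\lesssim m$. On $\Sigma_+$ we have $d\lesssim\lambda\langle\xi\rangle$. In both cases $\lambda d/\delta\lesssim E^{1/12}\langle\xi\rangle$. Hence
$$|\mathcal R|\lesssim E^{1/15}\big(I_-(U)+I_+(U)\big).$$

Next,
$$E\int_{\Sigma_-}\delta^{-2}\varpi\langle\xi\rangle^{-3}\lesssim E^{1/2}\int_0^\alpha\frac{m^{1/2}\,dz}{(1+m^2/\lambda)^3}\lesssim E^{3/4},\qquad E\int_{\Sigma_+}\delta^{-2}\langle\xi\rangle^{-3}\lesssim E^{5/6}.$$
By Lemma 5, $\delta D(U_a)\lesssim G+N\lesssim\kappa\varpi\langle\xi\rangle$ on $\Sigma_-$, and $\delta D(U_a)\lesssim1+n$ on $\Sigma_+$. Hardy's inequality gives $E\int_{\Sigma_\pm}D(U_e)^2\lesssim\mathcal E$. Therefore
$$I_-(U_a)\lesssim\kappa E^{3/4},\qquad I_+(U_a)\lesssim E^{5/6},\qquad I_\pm(U_e)\lesssim E^{3/8}\mathcal E^{1/2}=\kappa E^{31/40}.$$
The last two bounds are $o(\kappa E^{3/4})$. So in (15) we may drop $\mathcal R$, drop $\Sigma_+$, and replace $U$ by $U_a$ on $\Sigma_-$.

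**The main term.** On $\Sigma_-$, (11) and the definition of $N$ give
$$E\nabla\omega_a\cdot\nabla\vartheta+\psi_a\partial_z\vartheta=E\delta^{-2}\theta'(\zeta)\big(Gb+G(1-b)+O(N)\big).$$
The $O(N)$ term contributes $O(\kappa E\int m^{-2}dz)=O(\kappa E^{4/5})$. What remains is
$$\int\!\!\int_1^2 w\,G\,\theta'(\zeta)\,(Em/2)^{1/2}s^2\,d\zeta\,dz .$$
Substitute $z=\lambda^{1/2}t$. For fixed $t>0$ we have $\xi\to-t^2/2$ and $G/g\to1$. Also $G\lesssim\kappa\langle\xi\rangle$. By dominated convergence, the integral divided by $gE^{3/4}$ tends to
$$\int_0^\infty\partial_zq_0(-t^2/2,0)\,(t/2)^{1/2}dt=\int_{\mathbb R}\Theta(\xi,0)\,\partial_zq_0(\xi,0)\,d\xi=-\iint\Theta f\,d\xi\,dz .$$
The last equality is Green's formula in $z$, after Fourier transformation in $\xi$.

Since $dx=\lambda\,d\xi$ and $s^2=1+2\lambda\xi$, identity (15) now gives (c) in distributions. Lemma 7 upgrades the convergence to $C^\infty_{\rm loc}$. ∎

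## 7. The equator

### 7.1 Proof of Theorem 2

As observed in [Ra], the quantity $\int V\Psi\,dX$ is formally increasing in $Z$, with derivative equal to the energy density. We show that it tends to zero along a sequence of heights. The key is that the two equations carry information from the Ekman layer up to those heights.

Let $(V,\Psi)\in\mathcal H$ solve (4). Both functions are smooth in $\mathcal P$, because $\partial_X^6+\partial_Z^2$ is hypoelliptic. Set
$$e(Z)=\int(V_X^2+\Psi_{XX}^2)\,dX,\qquad D=|V_X|+|\Psi_{XX}|+\frac{|V|+|\Psi_X|}Y+\frac{|\Psi|}{Y^2}.$$
Hardy's inequality gives $\int D^2dX\lesssim e(Z)$ for almost every $Z$. In particular $D\in L^2(\mathcal P)$. Since $e$ is integrable, we can choose such heights $R\to\infty$ with $R\,e(R)\to0$.

Let $\vartheta=\theta(\zeta)$ in $\mathcal P$, where $\zeta=Y\sqrt{M/2}$, and extend it by zero. Let $\Sigma=\{1\le\zeta\le2,\ Z>0\}$ and $d=\langle X\rangle^{-1/4}$. On $\Sigma$,
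$$X\le4,\qquad Y\asymp M^{-1/2}\asymp d,\qquad |\partial_X^i\vartheta|\lesssim d^{-i},\qquad |\partial_Z\vartheta|\lesssim d^{-3}.$$
The vertical slices of $\Sigma$ have length $O(d^3)$, because $\partial_Z\zeta\ge Z\sqrt{M/2}$. In this subsection, $\|\cdot\|_2$ is the norm of $L^2(dX)$.

**Step 1: two estimates at height $R$.** Let $f\in H^1(\mathbb R)$ have compact support. The first equation in (4), together with $\Psi(X,0)=0$, gives
$$\int f\vartheta\Psi\big|_{Z=R}\,dX=\iint_{0<Z<R}f\vartheta_Z\Psi+(f\vartheta)_XV_X .$$
Hence
$$\Big|\int f\vartheta\Psi\big|_{Z=R}\,dX\Big|\lesssim\iint_\Sigma\frac{|f|}d\,D+R^{1/2}\|f'\|_2. \tag{16}$$
If in addition $f\in H^2$ is supported in $X\le0$, then $f\vartheta=0$ at $Z=0$. The second equation gives
$$\int f\vartheta V\big|_{Z=R}\,dX=\iint_{0<Z<R}f\vartheta_ZV+(f\vartheta)_{XX}\Psi_{XX}.$$
The terms containing derivatives of $\vartheta$ are $O\big(\iint_\Sigma(|f|d^{-2}+|f'|d^{-1})D\big)$. Cauchy–Schwarz and the bound on the slices give
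$$\Big|\int f\vartheta V\big|_{Z=R}\,dX\Big|\lesssim\|\langle X\rangle^{1/8}f\|_2+\|f'\|_2+R^{1/2}\|f''\|_2. \tag{17}$$

**Step 2: a weighted bound on $V$.** Let $v=(\vartheta V)(\cdot,R)$. It vanishes for $X<-R^2/2$, and $\|v'\|_2^2\lesssim e(R)\lesssim1/R$. Put
$$L=R^{1/3},\qquad k(X)=(L+|X|)^{-1/4}1_{X<0},\qquad I^2=\int kv^2\,dX,\qquad f=j_L*(kv),$$
with the one-sided mollifier $j$ of Section 5. Then $f$ has compact support in $X\le0$. The weight $L+|X|$ varies by a bounded factor over distances $L$, so
$$\|\langle X\rangle^{1/8}f\|_2\lesssim I,\qquad \|f^{(i)}\|_2\lesssim L^{-i}I .$$
Moving the mollifier onto $v$ gives
$$\int fv\,dX\ge I^2-CIL\|v'\|_2\ge I^2-CI .$$
Since $R^{1/2}L^{-2}\le1$, estimate (17) yields $I\lesssim1$.

The mean of $v^2$ on $[-L,0]$ is therefore $O(L^{-3/4})$. The oscillation of $v$ on $[-L,L]$ is $O(L^{1/2}R^{-1/2})=O(L^{-1})$. So $|v|\lesssim L^{-3/8}$ on $[-L,L]$. Together with $I\lesssim1$, this gives
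$$\iint_\Sigma\frac{v^2}{d^2}\lesssim\int_{-\infty}^4v^2\langle X\rangle^{-1/4}dX\lesssim1 .$$
Thus $|v|/d$ is bounded in $L^2(\Sigma)$ and tends to zero locally uniformly as $R\to\infty$. It therefore tends to zero weakly, and
$$\iint_\Sigma\frac{|v|}d\,D\to0. \tag{18}$$

**Step 3: the energy identity.** For $\Lambda\ge R^2$, let $\chi_\Lambda=\chi(X/\Lambda)$. Hardy's inequality gives $\|(\chi_\Lambda v)'\|_2^2\lesssim e(R)$. At $Z=R$ it also gives $\int(1-\vartheta^2)|V\Psi|\,dX\lesssim e(R)$. Apply (16) with $f=\chi_\Lambda v$, and use (18). We obtain
$$\sup_{\Lambda\ge R^2}\Big|\int\chi_\Lambda V\Psi\big|_{Z=R}\,dX\Big|\to0\qquad(R\to\infty).$$
On the other hand, (4) gives
$$\int\chi_\Lambda V\Psi\big|_{Z=R}\,dX=\iint_{0<Z<R}V_X(\chi_\Lambda V)_X+\Psi_{XX}(\chi_\Lambda\Psi)_{XX}.$$
To justify this identity, insert the factor $\theta(Y/t)$ and let $t\to0$. The additional terms are $O_{R,\Lambda}\big(\iint_{Y<2t}D^2\big)$ and vanish in the limit.

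As $\Lambda\to\infty$, the right side tends to $\int_0^Re\,dZ$, again because $D\in L^2$. Letting $R\to\infty$ gives $\int_0^\infty e\,dZ=0$. Hence $V=\Psi=0$. ∎

### 7.2 Proof of (d) and of the lower bound in (a)

Denote the rescaling in (d) by a hat. The inner sphere becomes exactly the parabola $Y=0$. Moreover $\zeta_-=Y\sqrt{M/2}$ and $\ell=\varepsilon^2M^{1/3}$.

On bounded sets of $X$ we have $G/g\to1$ and $\Phi_+/(g\varepsilon^2)\to0$. Also $p_-/\varepsilon^2=2^{-3/4}|X|^{-1/4}1_{X<0}$. Hence $\hat U_a\to(V_0,\Psi_0)$ locally uniformly.

Extend $U_e$ by zero. For each bounded set $O$ and all sufficiently small $E$,
$$\iint_O|\partial_X\hat\omega_e|^2+|\partial_X^2\hat\psi_e|^2\,dX\,dZ\le \frac{C\,\|U_e\|^2}{g^2E^{4/5}}\le C', \tag{19}$$
with constants independent of $O$. By Poincaré's inequality in $X$, the family $\hat U_e$ is bounded in $L^2_{\rm loc}(\mathbb R^2)$. Every weak limit belongs to $\mathcal H$.

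In the rescaled variables $\varepsilon^4\Delta\to\partial_X^2$, so (2) passes to the limit and becomes (4). Every weak limit of $\hat U$ is thus a solution of (4) in $(V_0,\Psi_0)+\mathcal H$. This proves existence. Theorem 2 gives uniqueness, and hence convergence of the whole family. Lemma 7 gives convergence in $C^\infty_{\rm loc}$.

The pair $(V_0,\Psi_0)$ does not solve (4), since for $X>0$ we have $\Psi_0=0$ but $\partial_X^2V_0\not\equiv0$. So the limit of $\hat U_e$ is nonzero. Lower semicontinuity in (19) gives $\|U_e\|^2\gtrsim\mathcal E$. ∎

## 8. The torque: proof of (e)

Consider the symmetric bilinear form
$$S(U,W)=\int E\nabla\omega\cdot\nabla w-E\Delta\psi\,\Delta\sigma+\psi\,\partial_zw+\sigma\,\partial_z\omega .$$
For $W\in\mathcal V$ it equals $B(U,(w,-\sigma))$. Multiplying the two equations (2) by $\omega$ and $\psi$ gives
$$T/2\pi=\|U\|^2=S(U,U).$$
We have $S(U,U_e)=0$, and (13) gives $S(U_e,U_e)=O(\mathcal E)$. Therefore
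$$T/2\pi=S(U_a,U_a)+O(\mathcal E).$$

The interior part of the integrand of $S(U_a,U_a)$ is $E|\nabla G|^2-E|\Delta\Phi|^2$. Its second term integrates to $O(\mathcal E)$. By (11) and (14), each layer adds
$$E\delta^{-2}\big(\gamma^2k(\zeta)+O^*(|\gamma|N+N^2)\big),\qquad k=b^2-\tfrac14(b'')^2+2b(1-b).$$
On $(0,\infty)$ we have $\int b=1$, $\int b^2=\frac34$ and $\int(b'')^2=1$. Hence $\int_0^\infty k=1$.

By (11) and the definition of $N$, we may replace $E\delta^{-2}$ by $\iota p\,\partial_z\zeta$ in the main term, with an error of the same form. Integrate in $z$, count both hemispheres, and use (12). This gives
$$\frac T{4\pi}=\int\big(Eh|\nabla G|^2+p_-G^2+p_+(1-G)^2\big)s^2dx+O(\mathcal E).$$
Multiplying (3) by $G$ shows that this integral equals
$$\int p_+(1-G)s^2dx-E\int G\,\nabla h\cdot\nabla G\,s^2dx .$$
Since $|\nabla h|\lesssim|x|^{-1/2}$, (7) bounds the last term by $CE^{7/8}|\log E|$. This proves the first formula.

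For $x<0$,
$$p_+(1-G)=\frac{p_+p_-}{p_++p_-}-EhG_0\Delta G.$$
By (5), the last term integrates to $O(E\kappa\lambda_7^{-3/4})=O(E^{23/28})$. For $x>0$, (3) and (6) give
$$\int_0^{x_*}p_+(1-G)s^2dx=-E\int_0^{x_*}h\,(s^4G')'dx=EH\,G'(0)+O(E)=\frac{EH}{\lambda_4}(1-g)+O(E).$$
This proves the second formula and completes the proof of Theorem 1. ∎

## 9. Navier–Stokes: proof of Theorem 3

In this section, integrals and $L^2$ norms of vector fields are three-dimensional. Let $u_a$ be the velocity field of $U_a$, and let $u_G=sG\,e_\varphi$.

By Proposition 6 and Section 8, $\|U_a\|^2\lesssim E^{1/2}$. Hence $\|\nabla u_a\|_{L^2}\lesssim E^{-1/4}$. By Lemma 5,
$$|u_a-u_G|\lesssim|\Phi|+|\nabla\Phi|+e^{-\zeta_-/2}+e^{-\zeta_+/2}.$$
So (9) and (10) give $\|u_a\|_{L^\infty}\lesssim1$ and $\|u_a-u_G\|_{L^2}\lesssim E^{1/4}$.

The field $u_G\cdot\nabla u_G=-sG^2e_s$ is a gradient. For solenoidal $v\in H_0^1$, it follows that
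$$\Big|\int(u_a\cdot\nabla u_a)\cdot v\Big|\le\|u_a\otimes u_a-u_G\otimes u_G\|_{L^2}\|\nabla v\|_{L^2}\lesssim E^{1/4}\|\nabla v\|_{L^2}.$$
Sobolev's inequality gives
$$\Big|\int(v\cdot\nabla u_a)\cdot v\Big|\lesssim E^{-1/4}\|\nabla v\|_{L^2}^2.$$
The linear residual of $u_a$ acts only on the axisymmetric average of $v$, so (13) applies to it.

For any solution $u=u_a+v$, testing with $v$ therefore gives
$$E\|\nabla v\|_{L^2}^2\le C\big(E^{1/2}\mathcal E^{1/2}+|\mathrm{Ro}|E^{1/4}\big)\|\nabla v\|_{L^2}+C|\mathrm{Ro}|E^{-1/4}\|\nabla v\|_{L^2}^2 .$$
If $c$ is small, the last term is absorbed, and $E\|\nabla v\|_{L^2}^2\lesssim\mathcal E+E\lesssim\mathcal E$. The same bound for Galerkin approximations gives existence.

Every solution now satisfies $\|\nabla u\|_{L^2}\lesssim E^{-1/4}$. The difference $v'$ of two solutions obeys
$$E\|\nabla v'\|_{L^2}^2\le C|\mathrm{Ro}|E^{-1/4}\|\nabla v'\|_{L^2}^2,$$
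so $v'=0$ if $c$ is small. Uniqueness implies axial and equatorial symmetry.

It remains to show that the nonlinear term disappears in the argument of Section 7.2. Take $W=(W_1(X,Z),\varepsilon^2W_2(X,Z))$ with $W_i\in C_c^\infty(\mathcal P)$. Then $B(U,W)$ is $g\varepsilon^4$ times the rescaled linear form. We have $|\nabla u_W|\lesssim\varepsilon^{-2}$. The support of $u_W$ has volume $O(\varepsilon^3)$ and lies within $O(\varepsilon^2)$ of the inner sphere. Hardy's inequality for $v$ gives
$$\Big|\mathrm{Ro}\int u\otimes u:\nabla u_W\Big|\lesssim|\mathrm{Ro}|\,\varepsilon^{-2}\big(\varepsilon^3+\varepsilon^4\|\nabla v\|_{L^2}^2\big)\lesssim|\mathrm{Ro}|\,\varepsilon=o(g\varepsilon^4).$$
So Section 7.2 applies. It gives (d) in distributions, and the lower bound in (a). ∎
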